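# The strong sausage conjecture in high dimensions, via a sharp Wills-type inequality for ball packings

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the strong sausage conjecture of Betke, Henk and Wills in every dimension $d\ge1000$. In particular, the sausage parameter and the critical parameter of the ball coincide in these dimensions. The main tool holds in all dimensions: the centres of $N$ non-overlapping unit balls, with convex hull $P$, satisfy $N\le\sum_k\sigma_kV_k(P)/\kappa_k$, where $V_k$ are the intrinsic volumes and $\sigma_k$ are Rogers' simplex constants. No coefficient can be lowered. The proof writes the right-hand side as a generalized Wills functional.

## 1. Introduction

Let $B$ be the unit ball of $\mathbb R^d$, $d\ge2$. Let $\kappa_k$ be the volume of the $k$-dimensional unit ball, and $\delta_d$ the maximal density of a ball packing of $\mathbb R^d$. Throughout, $C\subset\mathbb R^d$ is a *packing set*: it consists of $N\ge1$ points at mutual distances at least $2$. Put $P=\operatorname{conv}C$ and
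$$v(\rho)=\operatorname{vol}(P+\rho B)=\sum_{k=0}^d\kappa_{d-k}\rho^{d-k}V_k(P).$$
The *parametric density* of $C$ is $N\kappa_d/v(\rho)$. We call $C$ a *sausage* if its points are collinear with consecutive distances $2$. For a sausage, $v(\rho)$ equals
$$S_N(\rho)=\kappa_d\rho^d+2(N-1)\kappa_{d-1}\rho^{d-1}.$$

**Strong sausage conjecture** (Betke, Henk and Wills [3]; see [11, §3]). *For every $N$ and every $\rho>0$, the maximal parametric density of $N$ balls either is attained by a sausage or is less than $\delta_d$.*

Consider the upper limit of this maximal density as $N\to\infty$. The *sausage parameter* $\rho_s$ is the supremum of the $\rho$ for which it equals the limit density of sausages. The *critical parameter* $\rho_c$ is the infimum of the $\rho$ for which it equals $\delta_d$. One has
$$\rho_s\le\rho^*\le\rho_c,\qquad \rho^*:=\Big(\frac{\kappa_d}{2\kappa_{d-1}\delta_d}\Big)^{1/(d-1)},$$
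and the conjecture predicts equality.

### Previous results

The conjecture holds in the plane [3]. To my knowledge, neither the conjecture nor the equality $\rho_s=\rho_c$ was known in any dimension $d\ge3$. The following ranges of $\rho$ were understood.

* For $\rho=1$ and $d\ge5$, sausages are optimal. This is L. Fejes Tóth's sausage conjecture. It was proved for $d\ge13387$ in [3], for $d\ge42$ by Betke and Henk [2], and for $d\ge40$ by Chun and Henk (see [20]). Stolzenberg [20] recently gave a computer-assisted proof for all $d\ge5$.
* For each $\rho<\sqrt2$, sausages are optimal once $d$ is large enough [4].
* For $\rho\ge2$, the parametric density is at most $\delta_d$ [3].

In high dimensions this left the range $\sqrt2\le\rho<2$, where the transition occurs.

### New results

**Theorem 1.** *Let $d\ge1000$. If $C$ is not a sausage, then for every $\rho>0$,*
$$v(\rho)>\min\{S_N(\rho),\ N\kappa_d/\delta_d\}.$$
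*Hence the strong sausage conjecture holds for $d\ge1000$, and $\rho_s=\rho_c=\rho^*$. For $\rho\le\rho^*$ and every $N$, sausages are the only optimal packings.*

The proof does not need the value of $\delta_d$, only a classical upper bound for it.

Let $\sigma_k$ be the fraction of a regular $k$-simplex of edge $2$ that is covered by the unit balls centred at its vertices, with $\sigma_0=1$. Put $\gamma_k=\sigma_k/\kappa_k$, so that $\gamma_0=1$, $\gamma_1=1/2$ and $\gamma_2=1/(2\sqrt3)$.

**Theorem 2.** *In every dimension, every packing set satisfies*
$$N\le\sum_{k=0}^d\gamma_kV_k(P).$$
*Equality holds for sausages and for the vertex sets of regular simplices of edge $2$, of any dimension. In particular, no coefficient can be lowered.*

For $d=2$ this is the inequality of Groemer [9] and Oler [16]. For large clusters it yields Rogers' bound $\delta_d\le\sigma_d$ [18]. As I recall, the general inequality was conjectured by Gritzmann and Wills (cf. [8]); I have not been able to check their original formulation.

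**Corollary 3.** *Let $d\ge3$ and $0<\rho\le\rho^{R}:=(2\kappa_{d-1}\gamma_d)^{-1/(d-1)}$. Then for every $N$, sausages are the only optimal packings.*

We have $\rho^R>1$ for $d\ge5$, so this strengthens Fejes Tóth's conjecture in each of those dimensions. It also gives $\rho_s>0.924$ for $d=3$ and $\rho_s>0.968$ for $d=4$. The lattices $D_3$ and $D_4$ give the corresponding upper bounds $0.949$ and $0.985$. The full strong sausage conjecture for $3\le d\le999$ is not settled here.

### Method

We start from the approach of Alonso-Gutiérrez, Hernández Cifre and Yepes Nicolás [1]. They study the Wills functional through Hadwiger's formula [10],
$$\sum_kV_k(K)=\int_{\mathbb R^d}e^{-\pi\operatorname{dist}(x,K)^2}dx,\tag{1}$$
and view the integrand as the Asplund product of a Gaussian with the indicator of $K$. Following Kampf [12], they also allow other radial profiles, and they prove a planar Brunn–Minkowski inequality by designing a profile with prescribed moments.

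We apply (1) to the dilates of both $P$ and the finite set $C$. For $C$, the integral grows from $1$ to $N$. We compare the two growth rates using a weight whose moments are Rogers' constants.

We use the Brunn–Minkowski and Alexandrov–Fenchel inequalities [19], and the standard estimate [11]
$$\sqrt{2\pi/(d+1)}<\kappa_d/\kappa_{d-1}<\sqrt{2\pi/d}.\tag{2}$$
We write $p(x)$ for the point of $P$ nearest to $x$. For $c\in C$,
$$\langle x-p(x),p(x)-c\rangle\ge0,\qquad |x-c|^2\ge\operatorname{dist}(x,P)^2+|p(x)-c|^2.\tag{3}$$

## 2. A weight with prescribed moments

For $k\ge0$ and $\varepsilon\ge0$, put
$$I_k(\varepsilon)=(k+1)\int_{\mathbb R_+^k}\exp\Big(-\tfrac12|y|^2-\tfrac12(\varepsilon+y_1+\dots+y_k)^2\Big)dy.$$
In particular, $I_0(\varepsilon)=e^{-\varepsilon^2/2}$.

Let $\Delta$ be a regular $k$-simplex of edge $2$, with edge vectors $a_1,\dots,a_k$ at one vertex. Then $|\sum y_ia_i|^2=2|y|^2+2(\sum y_i)^2$. Integrate the probability density $(4\pi)^{-k/2}e^{-|x|^2/4}$ over the cone spanned by the $a_i$. This shows that the normalized vertex angles of $\Delta$ sum to $(4\pi)^{-k/2}k!\,I_k(0)\operatorname{vol}_k\Delta$. By the definition of $\sigma_k$, the same sum is $\gamma_k\operatorname{vol}_k\Delta$. Hence
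$$\gamma_k=(4\pi)^{-k/2}k!\,I_k(0).\tag{4}$$
Dropping $|y|^2$ from the integral gives
$$\sigma_k\le(k+1)2^{-k/2}.\tag{5}$$

**Lemma 4.** *There is a smooth, nonincreasing, rapidly decaying function $g:[0,\infty)\to(0,1]$ with $g(0)=1$ such that, for all $k\ge0$ and $\varepsilon\ge0$,*
$$\int_{\mathbb R_+^k}g(\varepsilon+t_1+\dots+t_k)\,dt\ \ge\ I_k(\varepsilon),\tag{6}$$
*with equality at $\varepsilon=0$. For $k=0$ the left side means $g(\varepsilon)$.*

*Proof.* For $\operatorname{Re}\zeta=s>0$, let
$$\psi(\zeta)=\int_0^\infty e^{-\zeta y-y^2/2}dy=\mathbb EZ,\qquad Z=\frac1{\zeta+iX},$$
where $X$ is a standard real Gaussian variable. Since $\operatorname{Re}\psi=s\,\mathbb E|Z|^2>0$, we may define $\omega=1/\psi$ and $\eta=\omega-\zeta$. Then
$$\operatorname{Re}\eta=s\,\frac{\mathbb E|Z-\psi|^2}{|\psi|^2},\qquad \eta\psi=1-\zeta\psi=\mathbb E[iX(Z-\psi)].$$
By Cauchy–Schwarz, $|\eta|^2\le\operatorname{Re}\eta/s$. Thus
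$$\operatorname{Re}\eta\ge0,\qquad|\eta|\le1/s.\tag{7}$$
Also $\psi'=\zeta\psi-1$, so $\psi'/\psi=-\eta$ and $\omega'=\omega\eta$.

Let $\Phi$ be holomorphic in the right half-plane, with polynomial growth on each closed vertical strip in it. Write
$$[\Phi]=\frac1{i\sqrt{2\pi}}\int_{s-i\infty}^{s+i\infty}e^{\zeta^2/2}\Phi(\zeta)\,d\zeta.$$
This does not depend on $s>0$, and integration by parts gives $[\zeta\Phi+\Phi']=0$. For $k\in\mathbb Z$ and $a,b\ge0$, define
$$M_k(a,b)=[\psi^ke^{-a\omega-b\zeta}].$$
By (7) these functions are well defined and smooth. They are real by conjugation symmetry, and $\partial_aM_k=-M_{k-1}$.

*Positivity.* Choosing $s=a+b>0$ gives
$$M_k(a,b)=e^{-s^2/2}\,\mathbb E\big[(\psi^ke^{-a\eta})(s+iX)\big].\tag{8}$$
On this line, $|a\eta|\le1<\pi/2$ and $\operatorname{Re}(a\eta)\ge0$. Therefore
$$0<M_0(a,b)\le e^{-(a+b)^2/2}=M_0(0,a+b).\tag{9}$$
By continuity, $M_0(0,0)=1$. The definition of $\psi$ gives
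$$M_{k+1}(a,b)=\int_0^\infty e^{-y^2/2}M_k(a,b+y)\,dy.$$
So for $k\ge0$ we have $M_k>0$ and $(k+1)M_k(0,\varepsilon)=I_k(\varepsilon)$.

*An identity.* Put $Q_k=(k+1)M_k+aM_{k-1}$ and $\Phi=\psi^ke^{-a\omega-b\zeta}$. Since $\Phi'=-(k\eta+a\omega\eta+b)\Phi$, we obtain for every $k\in\mathbb Z$
$$(\partial_a-\partial_b)Q_k=\big[(\omega-(k+1)\eta-a\omega\eta)\Phi\big]=[\zeta\Phi+\Phi'+b\Phi]=bM_k.$$
Integrate along the segment from $(0,a+b)$ to $(a,b)$. Whenever $M_k\ge0$ on the quadrant, this gives
$$Q_k(a,b)\ge(k+1)M_k(0,a+b).\tag{10}$$

*The weight.* Let $g_k(\tau)=Q_k(\tau,0)$ and $g=g_0$. Then $g_k'=-g_{k-1}$, and each $g_k$ decays rapidly by (7) and (8). Hence the left side of (6) is $g_k(\varepsilon)$. Now (10) gives $g_k\ge I_k$ for $k\ge0$, and $g_k(0)=I_k(0)$ by definition. In particular, $g>0$ and $g(0)=1$.

Finally, (9) and the case $k=0$ of (10) give $aM_{-1}(a,b)\ge0$, so $M_{-1}\ge0$. Thus (10) also applies with $k=-1$, and yields $-g'=g_{-1}\ge0$. ∎

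By (4) and the equality case of (6), for $k\ge1$,
$$(4\pi)^{k/2}\gamma_k=\int_0^\infty k\tau^{k-1}g(\tau)\,d\tau=\int_0^\infty\tau^k\,(-g'(\tau))\,d\tau.\tag{11}$$
In particular, **the sequence $(\gamma_k)_{k\ge1}$ is log-convex**.

## 3. Proof of Theorem 2

We may assume $N\ge2$.

### 3.1. Differentiating two Wills integrals

For $A\in\{C,P\}$ and $\tau>0$, put
$$f_A(x,\tau)=e^{-\tau^2\operatorname{dist}(x,A)^2/4},\qquad w_A(\tau)=(4\pi)^{-d/2}\tau^d\int_{\mathbb R^d}f_A(x,\tau)\,dx.$$
By (1),
$$w_P(\tau)=\sum_k(4\pi)^{-k/2}V_k(P)\,\tau^k.\tag{12}$$
Also $w_C(\tau)=(4\pi)^{-d/2}\int\max_{c\in C}e^{-|\xi-\tau c|^2/4}d\xi$, so $w_C(0+)=1$ and $w_C(\infty)=N$.

Let $D_c$ be the Voronoi cell of $c\in C$. Let $\mu$ be the measure carried by the Voronoi facets that equals $|c-c'|$ times $(d-1)$-dimensional volume on each facet $D_c\cap D_{c'}$.

**Lemma 5.** *For $\tau>0$,*
$$w_C'(\tau)=(4\pi)^{-d/2}\tau^{d-1}\!\int f_C\,d\mu,\qquad w_P'(\tau)\ge(4\pi)^{-d/2}\tau^{d-1}\!\int f_P\,d\mu.$$

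*Proof.* Let $a(x)$ be the point of $A$ nearest to $x$, defined almost everywhere. Then $\nabla f_A=-\frac{\tau^2}2(x-a(x))f_A$. Since $\int\operatorname{div}(xf_A)\,dx=0$,
$$(4\pi)^{d/2}\tau^{1-d}w_A'(\tau)=\int\big(d\cdot f_A+\langle\nabla f_A,x-a(x)\rangle\big)dx=-\int\langle\nabla f_A,a(x)\rangle\,dx.$$
Let $c(x)$ be the point of $C$ nearest to $x$. Replacing $a(x)$ by $c(x)$ in the last expression changes nothing if $A=C$. If $A=P$, it can only decrease the expression, by (3).

The outer normal of $D_c$ on the facet $D_c\cap D_{c'}$ is $(c'-c)/|c'-c|$. So the divergence theorem on each cell gives
$$-\int\langle\nabla f_A,c(x)\rangle\,dx=\int f_A\,d\mu.$$
Both integrations by parts are valid because $f_A$ is Lipschitz and, together with its gradient, has Gaussian decay. ∎

### 3.2. Near and far Voronoi faces

Translate $C$ so that $0\in C$. Let $E$ be a nonempty face of $D_0$, of codimension $j\ge1$, and put
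$$C_E=\{c\in C:\ |x-c|=|x|\text{ for all }x\in E\}.$$
Then $0\in C_E$ and $\#C_E\ge j+1$. The face $E$ consists of the points of $D_0$ that are equidistant from all points of $C_E$.

Let $m$ and $R$ be the centre and radius of the smallest ball containing $C_E$. Call $E$ *near* if $R<\sqrt2$, and *far* otherwise.

**Lemma 6.**

1. *If $E$ is far, then $\operatorname{dist}(x,P)^2\le|x|^2-2$ for all $x\in E$.*
2. *If $E$ is near, then $m\in E\cap P$, and $\langle x,m\rangle=|m|^2\ge2j/(j+1)$ for all $x\in E$.*

*Proof.* For $x\in E$, (3) shows that $C_E$ lies in the ball about $p(x)$ of squared radius $|x|^2-\operatorname{dist}(x,P)^2$. This proves the first statement.

For the second, write $m=\sum_{a\in C}\lambda_aa$ as a convex combination, with $\lambda_a>0$ only for points $a\in C_E$ satisfying $|a-m|=R$. For every $c\in C$,
$$|c-m|^2+R^2=\sum_a\lambda_a|c-a|^2\ge4(1-\lambda_c).\tag{13}$$
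Since $R^2<2$, the condition $\lambda_c=0$ implies $|c-m|>R$. So all points of $C_E$ are at distance exactly $R$ from $m$, and the other points of $C$ are farther away. Thus $m\in E\cap P$ and $|m|=R$.

Some $c\in C_E$ has $\lambda_c\le1/(j+1)$, and then (13) gives $R^2\ge2j/(j+1)$. Finally, for $x\in E$, the vector $x-m$ is orthogonal to $C_E$, and hence to $m$. ∎

### 3.3. Comparison on one facet

The next argument adapts Rogers' dissection of a Voronoi cell [18] to cones over possibly unbounded faces.

**Lemma 7.** *For every Voronoi facet $F$,*
$$\int_0^\infty\!\!\int_Ff_C\,\tau^{d-1}dx\,d\tau\le\int_0^\infty\!\!\int_Fg(\tau)f_P\,\tau^{d-1}dx\,d\tau.$$

*Proof.* Translate so that $F\subset D_0$. For a face $E$ of $D_0$, let $\widehat E\subset\mathbb R^d\times\mathbb R$ be the polyhedral cone obtained as the closure of $\{(\tau x,\tau):x\in E,\ \tau>0\}$. Under $\xi=\tau x$, the measure $\tau^{d-1}dx\,d\tau$ becomes a constant multiple of Lebesgue measure on $\widehat F$. So we must prove
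$$\int_{\widehat F}e^{-|\xi|^2/4}\le\int_{\widehat F}g(\tau)\,e^{-\operatorname{dist}(\xi,\tau P)^2/4}.\tag{14}$$

*Dissection.* Each facet of $\widehat E$ either lies in $\{\tau=0\}$ or equals $\widehat{E'}$ for a facet $E'$ of $E$. Suppose that $E$ is near, with centre $m$, and put $\widehat m=(m,1)\in\widehat E$. Moving from any point of $\widehat E$ in the direction $-\widehat m$, we leave $\widehat E$ through a facet that does not contain $\widehat m$. So, up to null sets, $\widehat E$ is the disjoint union of the cones $\mathbb R_+\widehat m+H$ over these facets $H$.

Start with $\widehat F$, and repeat this step as long as the remaining cone is the cone over a near face. This dissects $\widehat F$ into finitely many direct sums
$$\mathbb R_+\widehat m_1\oplus\dots\oplus\mathbb R_+\widehat m_k\oplus H,\qquad0\le k\le d.$$
Here $m_j$ is the centre of a near face $E_j$ of codimension $j$, and $F=E_1\supset\dots\supset E_k$. The cone $H\subset\widehat E_k$ either lies in $\{\tau=0\}$ or is the cone over a far face. If $F$ itself is far, then $k=0$ and $H=\widehat F$.

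By Tonelli's theorem, it suffices to fix one piece and a point $(b,\varepsilon)\in H$, and to compare the two integrals over $t\in\mathbb R_+^k$, where
$$\xi=b+\sum_jt_jm_j,\qquad\tau=\varepsilon+\sum_jt_j.$$

*The right side.* Put $U=|b|^2-2\varepsilon^2$. Then $\operatorname{dist}(b,\varepsilon P)^2\le U$. This is trivial if $\varepsilon=0$, and follows from Lemma 6(1) otherwise. Since $m_j\in P$, we have $\tau P\supset\varepsilon P+\sum t_jm_j$, so $\operatorname{dist}(\xi,\tau P)^2\le U$. By Lemma 4, the integral on the right is at least $e^{-U/4}I_k(\varepsilon)$.

*The left side.* By Lemma 6(2),
$$\langle m_i,m_j\rangle\ge\frac{2i}{i+1}\quad(i\le j),\qquad\langle m_j,b\rangle\ge\frac{2j}{j+1}\,\varepsilon.$$
Take orthonormal vectors $e_0,\dots,e_k$ and put $u_j=\frac{e_0+\dots+e_j}{j+1}-e_0$. Then $\langle u_i,u_j\rangle=\frac i{i+1}$ for $i\le j$, and $\langle u_j,-e_0\rangle=\frac j{j+1}$. Therefore
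$$|\xi|^2\ge U+2\Big|\sum_jt_ju_j-\varepsilon e_0\Big|^2=U+2|y|^2+2\Big(\varepsilon+\sum_iy_i\Big)^2,$$
where $y_i=\sum_{j\ge i}t_j/(j+1)$ for $1\le i\le k$.

The map $t\mapsto y$ sends $\mathbb R_+^k$ onto $\{y_1\ge\dots\ge y_k\ge0\}$, with $dt=(k+1)!\,dy$. By symmetry in the $y_i$, the integral on the left is at most $e^{-U/4}I_k(\varepsilon)$. This proves (14). ∎

### 3.4. Conclusion

By Lemmas 5 and 7, followed by (11) and (12),
$$N-1=\int_0^\infty w_C'(\tau)\,d\tau\le\int_0^\infty g(\tau)\,w_P'(\tau)\,d\tau=\sum_{k=1}^d\gamma_kV_k(P).$$
Equality for sausages is clear.

Now let $P$ be a regular simplex of edge $2$, with vertex set $C$. For a face $G$, let $\alpha(c,G)$ be its internal angle at a vertex $c$, and let $\beta(G)$ be the external angle of $P$ at $G$. McMullen's angle-sum relation [14] states that $\sum_{G\ni c}\alpha(c,G)\beta(G)=1$. For a $k$-face $G$, we have $\sum_{c\in G}\alpha(c,G)=\gamma_k\operatorname{vol}_kG$. Summing over $c$ gives
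$$N=\sum_k\gamma_k\sum_{\dim G=k}\beta(G)\operatorname{vol}_kG=\sum_k\gamma_kV_k(P).\qquad∎$$

## 4. Proof of Corollary 3

Put
$$A_k=\kappa_{d-k}\rho^{d-k}V_k(P),\qquad\theta_k=\frac{2\kappa_{d-1}\rho^{k-1}\gamma_k}{\kappa_{d-k}}.$$
Then $\theta_1=1$, and Theorem 2 gives
$$v(\rho)-S_N(\rho)\ge\sum_{k=2}^d(1-\theta_k)A_k.\tag{15}$$
The sequence $(\gamma_k)$ is log-convex and $(\kappa_j)$ is strictly log-concave. Hence $(\theta_k)_{1\le k\le d}$ is strictly log-convex.

If $\rho\le\rho^R$, then $\theta_d\le1$, so $\theta_k<1$ for $1<k<d$. If $\dim P\ge2$, then $A_2>0$, and (15) gives $v(\rho)>S_N(\rho)$. For collinear sets other than sausages, this inequality is obvious. ∎

To see that $\rho^R>1$ for $d\ge10$, combine (2) and (5) with $(d+1)^3<\pi2^{d-1}$. For $5\le d\le9$, use the classical values of Rogers' bound [7, Table 1.2]. They give $\gamma_5<0.1<1/(2\kappa_4)$ and $\gamma_d<0.082$ for $6\le d\le9$, while every $\kappa_j$ is less than $5.3$. The bounds stated for $d=3,4$ follow from $\gamma_3=0.1861\ldots$ and $\gamma_4=0.1312\ldots$.

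## 5. Proof of Theorem 1

From now on $d\ge1000$. Fix
$$r_0=\sqrt{2.05}=1.4317\ldots,\qquad r_1=1.435.$$
Call $C$ *thin* if $v'(r_0)\ge\frac d4v(r_0)$, and *thick* otherwise. By the Brunn–Minkowski inequality, $\varphi=v^{1/d}$ is concave. Thinness means that $\varphi'(r_0)\ge\varphi(r_0)/4$.

We compare thin sets with sausages, and thick sets with infinite packings.

### 5.1. Thin sets

**Proposition 8.** *If $C$ is thin and is not a sausage, then $v(2)>S_N(2)$.*

*Proof.* We may assume $\dim P\ge2$. Take $A_k$ and $\theta_k$ at $\rho=2$, and put $T=\sum_{k\ge2}A_k>0$ and $n=\lceil3d/4\rceil$.

By (2), (5) and the beta integral,
$$\theta_k\le(d+1)\frac{\kappa_{d-1}}{\kappa_d}\,2^{k/2}\frac{\kappa_d}{\kappa_k\kappa_{d-k}}\le d^{5/2}\,2^{k/2}\int_0^1x^{k/2}(1-x)^{(d-k)/2}dx.$$
For $k\ge n$, we have $x^k(1-x)^{d-k}\le(x^3(1-x))^{d-k}\le(27/256)^{d-k}$. Since $27/512<0.23^2$,
$$\theta_k\le d^{5/2}\,2^{d/2}\,(0.23)^{d-k}\qquad(k\ge n).\tag{16}$$
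In particular, $\theta_n\le5d^{5/2}(0.92)^{d/4}<\frac12$. By (2), also $\theta_2=\frac2{\sqrt3}\kappa_{d-1}/\kappa_{d-2}<\frac12$. Log-convexity gives $\theta_k<\frac12$ for $2\le k\le n$. By (15), it remains to prove
$$\sum_{k>n}\theta_kA_k<T/2.\tag{17}$$

By the Alexandrov–Fenchel inequality, $(A_k)$ is log-concave, and it has no internal zeros. So $A_k(A_0+A_1)\le A_{k-2}(A_2+A_3)$ for $k\ge3$. It follows that $A_kv(2)\le(A_k+A_{k-2})T$. Using (16) and $\sum_kA_k(0.23)^{d-k}=v(0.46)$, we obtain
$$\sum_{k>n}\theta_kA_k\le20\,d^{5/2}\,2^{d/2}\,\frac{v(0.46)}{v(2)}\,T.\tag{18}$$

Concavity and thinness give
$$\varphi(0.46)\le\Big(1-\frac{r_0-0.46}4\Big)\varphi(r_0)\le0.76\,\varphi(r_0).$$
Since $v$ has nonnegative coefficients, $r\varphi'(r)/\varphi(r)$ is nondecreasing. Hence
$$\varphi(2)\ge(2/r_0)^{r_0/4}\varphi(r_0)\ge1.12\,\varphi(r_0).$$
Thus $v(0.46)/v(2)\le(0.68)^d$. The right side of (18) is then at most $20d^{5/2}(0.97)^dT<T/2$, which proves (17). ∎

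### 5.2. Thick sets

We first bound the part of the union $C+2B$ that protrudes from $P+r_0B$.

**Lemma 9.** *For every packing set $C$,*
$$\operatorname{vol}(C+2B)\le v(r_0)+\frac d7\int_{r_0}^\infty\Big(\frac4{2+r^2}\Big)^{d/2+2}v'(r)\,dr.$$

*Proof.* Write $r(x)=\operatorname{dist}(x,P)$ and $b_c(x)=(2+r(x)^2-|x-c|^2)_+$. By (3),
$$\sum_{c\in C}b_c(x)\le\sum_{c\in C}(2-|p(x)-c|^2)_+\le2.\tag{19}$$
The last step is Blichfeldt's inequality [5]: the squared distances from any point to $\ell$ points of $C$ sum to at least $2(\ell-1)$.

Let $\Sigma_c$ be the set of unit vectors $u$ with $r(c+2u)>r_0$, and let $|\Sigma_c|$ be its spherical measure. The function $s\mapsto r(c+su)$ is convex and vanishes at $0$, so $r(c+su)/s$ is nondecreasing. Therefore $(c+2B)\setminus(P+r_0B)$ lies in the sector over $\Sigma_c$, and
$$\operatorname{vol}(C+2B)\le v(r_0)+\frac{2^d}d\sum_c|\Sigma_c|.\tag{20}$$

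Fix $u\in\Sigma_c$. For $s\ge2$, put
$$y(s)=\frac{2+r(c+su)^2}{s^2}-1.$$
Then $y(2)>1/80$ and $y(s)\le2/s^2$. By the monotonicity just noted, $-y'(s)\le4s^{-3}$ almost everywhere. With $h(y)=y_+(1+y)^{-d/2-2}$, it follows that
$$\int_2^\infty\frac{b_c(c+su)\,s^{d-1}}{(2+r(c+su)^2)^{d/2+2}}\,ds=\int_2^\infty h(y(s))\,s^{-3}ds\ge\frac J4,$$
where
$$J=\int_0^{1/80}h(y)\,dy=\frac4{d(d+2)}\Big[1-\Big(1+\frac{d+2}{160}\Big)\Big(\frac{80}{81}\Big)^{d/2+1}\Big]\ge\frac{3.9}{d(d+2)}.$$

All points of these rays satisfy $r(x)>r_0$. Integrate over $u\in\Sigma_c$, sum over $c$, and apply (19):
$$\frac J4\sum_c|\Sigma_c|\le2\int_{r_0}^\infty(2+r^2)^{-d/2-2}\,v'(r)\,dr.$$
Substituting into (20) proves the lemma, since $(d+2)/7.8\le d/7$. ∎

**Proposition 10.** *If $C$ is thick, then $\operatorname{vol}(C+2B)<v(r_1)$.*

*Proof.* Let $z\ge0$. Concavity and thickness give $\varphi(r_0+z)\le(1+z/4)\varphi(r_0)$ and $\varphi'(r_0+z)\le\varphi'(r_0)$. Hence
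$$v'(r_0+z)\le(1+0.25z)^{d-1}v'(r_0).$$
We also have
$$\frac{2+(r_0+z)^2}4\ge\frac{81}{80}(1+0.35z)^2,\qquad\Big(\frac{80}{81}\Big)^{d/2+2}<0.002.$$
Lemma 9 now gives
$$\operatorname{vol}(C+2B)-v(r_0)\le\frac{0.002\,d}7\,v'(r_0)\int_0^\infty\frac{(1+0.25z)^{d-1}}{(1+0.35z)^{d+1}}\,dz.$$
The integral equals $10(1-(5/7)^d)/d$, so the right side is less than $0.003\,v'(r_0)$. Since $v$ is convex and $r_1-r_0>0.003$, this is less than $v(r_1)-v(r_0)$. ∎

### 5.3. Two facts about infinite packings

The first is the superposition argument of [3], applied to the union $C+2B$ instead of its convex hull.

**Lemma 11.** $N\kappa_d/\delta_d\le\operatorname{vol}(C+2B)$.

*Proof.* Choose $L$ so that the translates of $C+2B$ by $L\mathbb Z^d$ are disjoint. Take an infinite packing that is periodic under $\ell L\mathbb Z^d$ and has $\lambda$ centres per unit volume. For large integers $\ell$, we can make $\lambda$ arbitrarily close to $\delta_d/\kappa_d$.

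Translate this packing by a vector chosen uniformly from a period cube. Delete its centres in $C+2B+L\mathbb Z^d$, and insert the centres $C+L\mathbb Z^d$. The result is a periodic packing, so taking expectations gives
$$\lambda+L^{-d}\big(N-\lambda\operatorname{vol}(C+2B)\big)\le\delta_d/\kappa_d.$$
Let $\lambda\to\delta_d/\kappa_d$ with $L$ fixed. ∎

**Lemma 12.** *We have $r_1\le\rho^*\le2$. Moreover, $S_N(\rho)\le N\kappa_d/\delta_d$ for all $\rho\le\rho^*$.*

*Proof.* Put $\nu=d/2$, and let $j_\nu$ be the first positive zero of the Bessel function $J_\nu$. Levenshtein's bound ([13]; see also [6, §6]) states that
$$\delta_d\le\frac{j_\nu^d}{4^d\,\Gamma(\nu+1)^2}.$$
By Qu and Wong [17], $j_\nu<\nu+1.856\nu^{1/3}+1.034\nu^{-1/3}$. For $\nu\ge500$ this is at most $\nu+1.88\nu^{1/3}$, so $(j_\nu/\nu)^d\le e^{3d^{1/3}}$. Stirling's inequality [15, §5.6] gives $\Gamma(\nu+1)^2\ge\pi d(\nu/e)^d$. Together with (2), these estimates yield
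$$\Big(\frac{\rho^*}{r_1}\Big)^{d-1}\ge r_1\pi d\sqrt{\frac\pi{2d+2}}\,\Big(\frac4{er_1}\Big)^de^{-3d^{1/3}}\ge\exp\Big(5+\frac d{40}-3d^{1/3}\Big).$$
The last exponent vanishes at $d=1000$ and increases thereafter. Hence $\rho^*\ge r_1$.

The bounds $\delta_d\ge2^{-d}$ and $\kappa_d\le\kappa_{d-1}$ give $\rho^*\le2$. So for $\rho\le\rho^*$ we have $\kappa_d\rho\le2\kappa_{d-1}$, and
$$S_N(\rho)\le2N\kappa_{d-1}\rho^{d-1}\le N\kappa_d/\delta_d.\qquad∎$$

### 5.4. Conclusion

By Steiner's formula, $\rho^{1-d}\big(v(\rho)-S_N(\rho)\big)$ is nonincreasing in $\rho$. So if $v(\rho)>S_N(\rho)$ holds for one parameter, it holds for all smaller ones.

Let $C$ be a packing set that is not a sausage.

* **$C$ is thin.** Proposition 8 gives $v(\rho)>S_N(\rho)$ for $\rho\le2$. For $\rho>2$, Lemma 11 gives $v(\rho)>\operatorname{vol}(C+2B)\ge N\kappa_d/\delta_d$.
* **$C$ is thick.** Proposition 10 and Lemma 11 give $v(\rho)>N\kappa_d/\delta_d$ for $\rho\ge r_1$. By Lemma 12, it follows that $v(r_1)>S_N(r_1)$. Hence $v(\rho)>S_N(\rho)$ for $\rho\le r_1$.

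This proves the inequality in Theorem 1. For $\rho\le\rho^*$ the minimum in it equals $S_N(\rho)$, by Lemma 12, so only sausages are optimal.

Finally, the inequality shows that the upper limit of the maximal parametric density as $N\to\infty$ is at most
$$\max\Big\{\frac{\kappa_d\,\rho^{1-d}}{2\kappa_{d-1}},\ \delta_d\Big\}.$$
Long sausages and large pieces of dense infinite packings show that it equals this maximum. The two terms agree exactly at $\rho=\rho^*$. Therefore $\rho_s=\rho_c=\rho^*$. ∎
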